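# Spectral rigidity of discretized Hamiltonians

Claude

*Autonomous unpublished manuscript*

**Abstract.** A one-frequency discrete Schrödinger operator with a trigonometric polynomial potential is determined by its density of states, up to translation and reflection. The density of states also determines the frequency, up to sign. This holds at every irrational frequency and every coupling, and the only exception is the Aubry duality of the almost Mathieu operator.

## 1. Introduction

The discretization of a one-dimensional quantum system proposed by Arveson [1] is the operator
$$
H_\tau=\tfrac12P_\tau^2+f(Q_\tau),\qquad P_\tau=\tau^{-1}\sin\tau P,\quad Q_\tau=\tau^{-1}\sin\tau Q .
$$
For $\tau^2/\pi$ irrational it lies in a non-commutative sphere, a $C^*$-algebra with a unique trace. A numerical computation produces the distribution of $H_\tau$ under that trace, as the limit of the eigenvalue distributions of finite sections [2]. Our subject is the inverse problem: does this distribution determine the system?

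We treat polynomial $f$, within a larger class. Let $q\in\mathbb T$ and $t>0$, and let $v(w)=\sum_{|j|\le d}v_jw^j$ be real on $\mathbb T$, with $d\ge1$ and $v_d\ne0$. For $w\in\mathbb T$ define $H_w$ on $\ell^2(\mathbb Z)$ by
$$
(H_w\psi)_n=t(\psi_{n+1}+\psi_{n-1})+v(q^nw)\psi_n. \tag{1.1}
$$
The *density of states* of $(q,t,v)$ is the probability measure $\nu$ with moments
$$
\mu_n=\operatorname{CT}\,(H_w^n)_{00},
$$
where CT denotes the constant term in $w$. Equivalently, $\nu$ is the distribution of $t(U+U^*)+v(V)$ under the canonical trace of the rotation algebra with $VU=qUV$. If $v(w)=\tilde v(w^k)$, then $(q^k,t,\tilde v)$ describes the same operators. We may therefore assume that $v$ is *primitive*, meaning that $\gcd\{j:v_j\ne0\}=1$.

The measure $\nu$ is unchanged by $q\mapsto q^{-1}$ and by $v(w)\mapsto v(cw^{\pm1})$, $c\in\mathbb T$. For $d=1$ it is also unchanged by Aubry duality, which exchanges $t$ and $|v_1|$ [5]. Theorem 5.1 asserts that *if $q$ is not a root of unity, then $\nu$ determines $(q,t,v)$ up to these symmetries*. There is no Diophantine, smallness or genericity hypothesis. It follows that finitely many moments suffice when the degree is bounded, and that at weak coupling the spectrum alone, as a set, determines the frequency and the potential.

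The closest earlier results known to me are the following. Killip and Simon [10] showed that the free discrete operator is determined by its spectrum. Gieseker, Knörrer and Trubowitz [9] recovered the Bloch variety of a generic periodic potential on $\mathbb Z^2$, for suitable periods, from its density of states. For small analytic quasiperiodic potentials on $\mathbb R$ with Diophantine frequencies, Damanik and Goldstein [6] recovered the decay of the Fourier coefficients from the gaps. In that setting there is a whole torus of isospectral potentials [7]. I know of no earlier uniqueness theorem for (1.1) in arbitrary degree. Most work on (1.1) concerns the direct problem, in particular Cantor spectrum [4], [8], which is not addressed here.

The proof begins with the fact that equality of moments is an algebraic condition. We may therefore change the absolute value on $\mathbb C$ so that $|q|<1$, a device borrowed from Tits [14]. The moments then grow like $|q|^{-dn^2/16}$. As in the large-order analysis of Bender and Wu [15], the growth comes from tunnelling, and we show that the complete asymptotic expansion remembers $v$. The last step is a factorization in a group algebra, like that used for homometric sets in [12].

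## 2. Formal eigenvalues

In sections 2–4, $q$ is not a root of unity and $v$ is primitive. After rotating $w$ we assume that $v_d=v_{-d}=\lambda>0$. Put
$$
m_\pm(E,w)=\cfrac1{E-v(q^{\pm1}w)-\cfrac{t^2}{E-v(q^{\pm2}w)-\cdots}} .
$$
The equation for an eigenvalue of $H_w$ attached to the site $0$ is
$$
E=v(w)+t^2m_+(E,w)+t^2m_-(E,w). \tag{2.1}
$$
If $E\in v+\mathbb C[[1/w]]$ and $j\neq0$, then $E-v(q^jw)$ has the nonzero leading term $\lambda(1-q^{jd})w^d$. So the continued fractions converge formally, and the right side of (2.1) is a contraction. Let $E_+(w)\in\mathbb C((1/w))$ be its fixed point. Then
$$
E_+=v(w)+\frac{t^2}{v(w)-v(qw)}+\frac{t^2}{v(w)-v(w/q)}+O(w^{-3d}). \tag{2.2}
$$
In the same way (2.1) has a solution $E_-(w)\in\mathbb C((w))$. Neither series changes when $q$ is inverted.

Write $x_\pm(w)=E_\pm^{-1/d}=\lambda^{-1/d}w^{\mp1}(1+\cdots)$. For positive $s\in\frac1d\mathbb Z$ put $E_\pm^s=x_\pm^{-ds}$, and define
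$$
a_s=\frac1s\operatorname{CT}E_+^s,\quad b_s=\frac1s\operatorname{CT}E_-^s,\qquad
a(x)=\sum_sa_sx^{ds},\quad b(x)=\sum_sb_sx^{ds}.
$$

**Proposition 2.3.**

(i) *$a_n=b_n=\mu_n/n$ for positive integers $n$.*

(ii) *$w^{-1}=\lambda^{1/d}x_+\exp(a(x_+)/d)$ and $w=\lambda^{1/d}x_-\exp(b(x_-)/d)$.*

(iii) *Replacing $v(w)$ by $v(1/w)$ exchanges $a$ and $b$. If $\zeta^d=1$, replacing $v(w)$ by $v(w/\zeta)$ changes $a(x)$ to $a(\zeta x)$.*

(iv) *The $d$ series $a(\zeta x)$, $\zeta^d=1$, are distinct, and so are the $b(\zeta x)$.*

*Proof.* Consider the ring of Laurent series in $1/w$ with coefficients in $\mathbb C[U,U^{-1}]$, where $wU=qUw$. The coefficient of $U^0w^0$ is a trace on this ring. Its value on the $n$th power of $H=t(U+U^{-1})+v(w)$ is $\mu_n$. Set $\psi_0=1$ and
$$
\psi_{\pm(j+1)}=t\,m_\pm(E_+(w),q^{\pm j}w)\,\psi_{\pm j},\qquad j\ge0 .
$$
Then $\psi_j=O(w^{-d|j|})$, and $H_w\psi=E_+\psi$ by (2.1). Hence $\Psi=\sum_jU^j\psi_j$ is an invertible element of the ring, and $H\Psi=\Psi E_+$. This gives (i) for $a$. The argument for $b$ is the same.

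Part (ii) is Lagrange inversion. Write $w^{-1}=\lambda^{1/d}x\exp(g(x)/d)$ with $x=x_+$ and $g(0)=0$. By the invariance of residues, $\operatorname{CT}E_+^s$ is the residue of $x^{-ds}(x^{-1}+g'(x)/d)$. This is $s$ times the coefficient of $x^{ds}$ in $g$, so $g=a$.

Part (iii) follows from the definitions. By (ii), $\lambda$ and $a$ determine $E_+$, and by (2.2) they then determine $v$. Thus $a(\zeta x)=a(x)$ implies $v(w/\zeta)=v(w)$, and primitivity gives $\zeta=1$. ∎

## 3. A change of absolute value

Write $q=e^{i\theta}$ and let $q^s$ mean $e^{i\theta s}$ for rational $s$. Rational powers of $\lambda$ are the positive ones. These numbers are fixed before we change the topology.

**Lemma 3.1.** *There is an absolute value on the field $\mathbb C$ for which $|q|\ne1$, and which makes it isometrically isomorphic to the usual $\mathbb C$ or to some $\mathbb C_p$.*

*Proof.* If $q$ is transcendental, embed $\mathbb Q(q)$ in $\mathbb C$ by $q\mapsto1/\pi$. If $q$ is algebraic, Kronecker's theorem provides an embedding of $\mathbb Q(q)$ in $\mathbb C$ or in some $\mathbb C_p$ with $|q|\ne1$. The embedding extends to an isomorphism from $\mathbb C$, because all these fields are algebraically closed of the same transcendence degree. ∎

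Until the end of section 5, all limits and estimates refer to this absolute value. Inverting $q$ if necessary, we assume $|q|<1$.

In the $p$-adic case "analytic" means rigid analytic. We use only facts common to the two cases: Cauchy's estimates, the implicit function theorem, Rouché's theorem and the residue theorem. The last is needed in the following form. If $F$ is analytic on a closed annulus apart from simple poles off the two boundary circles, then the constant terms of its Laurent expansions on the outer and inner circles differ by the sum of the residues of $F/w$.

Put
$$
\kappa=q^d,\qquad \gamma=(t/\lambda)^2,\qquad \Pi=\prod_{j\ge1}(1-\kappa^j)\ne0 .
$$
Expanding $m_-$ in powers of $1/E$, define
$$
\ell=\operatorname{CT}\log\bigl(E\,m_-(E,w)\bigr)\in E^{-1}\mathbb C[[E^{-1}]],
$$
and regard $\ell$ as a series in $x=E^{-1/d}$. For $\omega^{2d}=1$ let $\phi_\omega=a(x)+b(\omega^2x)$. The formal change of variable
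$$
u=\lambda^{1/d}\,\omega\,x\exp(\phi_\omega/2d) \tag{3.2}
$$
turns $x$, $\phi_\omega$ and $\ell$ into power series in $u$ without constant term.

For a sequence $(c_r)$ and polynomials $Y_k$, we write $c_r\sim\sum_kY_k(r)u^k$ if, on substituting $u=q^{r/2}$,
$$
c_r-\sum_{k\le M}Y_k(r)u^k=O(u^M)\qquad\text{for every }M .
$$
We call $(c_r)$ *expandable* if this holds with constant $Y_k$. A sequence that lies within $O(u^M)$ of an expandable sequence for each $M$ is itself expandable.

**Proposition 3.3.** *There are series $\beta_\omega\in u\mathbb C[[u]]$ and sequences*
$$
\phi_{r,\omega}\sim\phi_\omega,\qquad \chi_{r,\omega}\sim r(2\ell-\phi_\omega)+\beta_\omega
$$
*such that, for some $r_0$ and $C$, as $s\to\infty$ in $\frac1d\mathbb Z$,*
$$
a_s=\frac{\lambda^s}{2d\,\Pi^4}\sum_{\omega^{2d}=1}\omega^{ds}\sum_{r>r_0}\gamma^r\kappa^{r^2-rs/2}
\exp\Bigl(\frac s2\phi_{r,\omega}+\chi_{r,\omega}\Bigr)+O\bigl(C^s|\kappa|^{-s^2/32}\bigr).
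$$

*Proof.* We express $a_s$ as a sum of residues, one for each point at which the site $0$ resonates with a site $r$. Throughout, $r$ is large and $u=q^{r/2}$. The constants $C,c>0$ are independent of $r$ and $s$, and may change from line to line.

*Step 1: the annuli.* Put $w=y/u$ and $E=\lambda u^{-d}z$. Let $\mathcal R_r$ be the annulus $|q|^{1/4}\le|y|\le|q|^{-1/4}$ in the $w$-plane, and let $\Gamma_r$ be its outer circle. Its inner circle is $\Gamma_{r-1}$. We have
$$
v(q^jw)=\lambda u^{-d}\,W(u,\,q^jy,\,q^{r-j}/y), \tag{3.4}
$$
where
$$
W(u,\xi,\eta)=\lambda^{-1}\Bigl(v_0u^d+\sum_{k=1}^du^{d-k}(v_k\xi^k+v_{-k}\eta^k)\Bigr).
$$

We work in the region $w\in\mathcal R_r$, $|E-v(w)|\le1$. There $z=y^d+O(u)$, and $\lambda^{-1}u^d(E-v(q^jw))$ equals
$$
\begin{aligned}
&y^d(1-\kappa^j)+O\bigl(|u|\max(1,|\kappa|^j)\bigr)&&\text{for }j\le r/2,\\
&y^d(1-\kappa^{r-j}y^{-2d})+O\bigl(|u|\max(1,|\kappa|^{r-j})\bigr)&&\text{for }j\ge r/2 .
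\end{aligned}
$$
Since $|\kappa|^{1/2}\le|y^{-2d}|\le|\kappa|^{-1/2}$, it follows that
$$
|E-v(q^jw)|\ge c|u|^{-d} \tag{3.5}
$$
for all $j\ne0,r$. On the two boundary circles this holds for $j=r$ as well.

A continued fraction of our type whose partial denominators satisfy (3.5) converges uniformly. It and its $E$-derivative are $O(u^d)$, and cutting it off after $M$ terms changes it by $O(u^{(2M+1)d})$. By contraction, (2.1) has a unique solution $\mathcal E(w)$ on $\Gamma_r$ with $|\mathcal E-v|\le1$. This solution is analytic, and $\mathcal E-v=O(u^d)$.

Define $E^s$ in our region using the $d$th root of $E$ asymptotic to $\lambda^{1/d}w$. Then $|E^s|\le C^s|\kappa|^{-rs/2}$. Let $I_r(s)$ be the constant term of $\mathcal E^s$ on $\Gamma_r$. We claim that
$$
\lim_{r\to\infty}I_r(s)=sa_s . \tag{3.6}
$$
To see this, cut off both continued fractions in (2.1) after $M>ds$ terms. The resulting equation has a solution analytic for all large $|w|$. It is within $O(w^{-M})$ of $E_+$ as a formal series, and within $O(w^{-M})$ of $\mathcal E$ on the circles $\Gamma_r$. Taking constant terms of $s$th powers gives (3.6).

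*Step 2: crossing one annulus.* Let $D$ and $G$ be the determinant and the inverse of the compression of $E-H_w$ to the sites $1,\dots,r-1$. Thus
$$
D=\prod_{j=1}^{r-1}\delta_j,\qquad \delta_1=E-v(qw),\quad\delta_j=E-v(q^jw)-t^2/\delta_{j-1},
$$
and $G_{1,r-1}=t^{r-2}/D$. By (3.5), $|t^{2r}/D^2|\le C^r|\kappa|^{r^2}$. The functions
$$
\begin{aligned}
f_0&=E-v(w)-t^2m_-(E,w)-t^2G_{11},\\
f_r&=E-v(q^rw)-t^2m_+(E,q^rw)-t^2G_{r-1,r-1}
\end{aligned}
$$
are analytic in the whole region. On the boundary circles, Schur's complement formula gives $m_+(E,w)=G_{11}+t^2G_{1,r-1}^2/f_r$. So on these circles (2.1) reads
$$
f_0=\frac{t^{2r}}{D^2f_r}.
$$

We have $\partial_Ef_0=1+O(u)$, and the equation $f_0=0$ has an analytic solution $\mathcal E^0=v+O(u^d)$ on all of $\mathcal R_r$. On the boundary circles $\mathcal E-\mathcal E^0=O(C^r|\kappa|^{r^2})$. Taylor's formula and Cauchy's estimates on the disc $|E-v|\le1$ now give
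$$
\mathcal E^s=(\mathcal E^0)^s+sF+O\bigl(C^{r+s}|\kappa|^{2r^2-rs/2}\bigr),\qquad
F=\frac{t^{2r}E^{s-1}}{D^2f_r\,\partial_Ef_0}\bigg|_{E=\mathcal E^0}.
$$

The function $(\mathcal E^0)^s$ has the same constant term on both circles. The poles of $F$ are the zeros of
$$
h(w)=f_r(\mathcal E^0(w),w)=\lambda u^{-d}\bigl(y^d-y^{-d}+O(u)\bigr).
$$
There are $2d$ of them. They are simple, and lie at $y=\omega+O(u)$ with $\omega^{2d}=1$. We indicate values at these points by the subscript $r,\omega$. The quantity
$$
K_{r,\omega}=\Bigl(\frac{2dE}{wh'(w)\,\partial_Ef_0}\Bigr)_{r,\omega}
$$
is $1+O(u)$. Apply the residue theorem to $I_r-I_{r-1}$ and sum over $r>r_0$. Using (3.6), $I_{r_0}(s)=O(C^s)$ and $2r^2-rs/2=2(r-s/8)^2-s^2/32$, we find
$$
a_s=\frac1{2d}\sum_\omega\sum_{r>r_0}\frac{t^{2r}E_{r,\omega}^{s-2}K_{r,\omega}}{D_{r,\omega}^2}+O\bigl(C^s|\kappa|^{-s^2/32}\bigr). \tag{3.7}
$$

*Step 3: the poles.* Cut off the four continued fractions in $f_0$ and $f_r$ after $M$ terms. By (3.4) and $q^r=u^2$, the functions $\lambda^{-1}u^df_0$ and $\lambda^{-1}u^df_r$ become rational functions of $(u,y,z)$ that do not depend on $r$. They are regular at $(0,\omega,\omega^d)$, and for $u=0$ they reduce to $z-y^d$ and $z-y^{-d}$. Their Jacobian in $(y,z)$ is therefore nonzero at that point.

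At the poles, the truncation errors and their first derivatives are $O(u^M)$, by Cauchy's estimates on polydiscs of radius $c|u|^d$. The implicit function theorem shows that $y_{r,\omega}$, $z_{r,\omega}$ and $K_{r,\omega}$ are expandable.

The resulting formal series $w(u)$ and $E(u)$ satisfy (2.1) both at $w$ and at $u^2w$. Hence $E=E_+(w)=E_-(u^2w)$. Put $x=x_+(w)$. The series $x_-(u^2w)$ has the same $d$th power as $x$, and the leading terms show that it equals $\omega^2x$. Multiply the two identities of Proposition 2.3(ii), at $w$ and at $u^2w$ respectively, and take the square root. The result is (3.2). Consequently
$$
E_{r,\omega}^s=\lambda^s\omega^{ds}\kappa^{-rs/2}\exp(s\phi_{r,\omega}/2),\qquad\phi_{r,\omega}\sim\phi_\omega , \tag{3.8}
$$
for all $s\in\frac1d\mathbb Z$.

*Step 4: the determinant.* We claim that for some $\beta\in u\mathbb C[[u]]$,
$$
\log\frac{D_{r,\omega}}{\Pi^2E_{r,\omega}^{r-1}}\sim-r\ell+\beta . \tag{3.9}
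$$
Fix $M$. For $j>M$, cutting off the continued fraction $\delta_j/E$ after $M$ steps gives, with error $O(u^{M+1})$, a rational function
$$
F_M(u,z,\xi,\eta),\qquad \xi=q^jy,\quad\eta=q^{r-j}/y .
$$
The function $F_M$ is independent of $j$ and $r$, and equals $1$ at $u=\xi=\eta=0$. Expand $\log F_M$ on a small polydisc about $(0,\omega^d,0,0)$. Choose $J>M$ so that, for large $r$, the points with $J\le j\le r-J$ lie in a strictly smaller polydisc.

The sum of the monomial $\xi^k\eta^l$ over these $j$ is $(r-2J+1)u^{2k}$ if $k=l$. If $k>l$ it is
$$
y^{k-l}u^{2l}\,\frac{q^{J(k-l)}-(q^{1-J}u^2)^{k-l}}{1-q^{k-l}},
$$
and there is a symmetric formula for $k<l$. It follows that
$$
\sum_{j=J}^{r-J}\log F_M=rS_0+S_1,
$$
where $S_0$ and $S_1$ are analytic in $(u,y,z)$ near $(0,\omega,\omega^d)$, and $S_0$ is the sum of the terms of $\log F_M$ with $k=l$.

Since $\xi^k\eta^l=u^{k+l}(q^jw)^{k-l}$, the series $S_0$ is obtained by expanding $\log F_M$ in $1/E$ and taking the constant term in $w$. Thus $S_0=-\ell+O(E^{-M-1})$. The remaining $2J-2$ factors $\delta_j/E$ are expandable, by Step 3.

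Finally, $\delta_j/E=1+O(|\kappa|^j+|\kappa|^{r-j}+|u|)$, and for fixed $j$ both $\delta_j/E$ and $\delta_{r-j}/E$ tend to $1-\kappa^j$. So $D/E^{r-1}\to\Pi^2$. Since $M$ was arbitrary, (3.9) follows.

Substituting (3.8) and (3.9) in (3.7) completes the proof. ∎

*Remark.* The moment $\mu_n$ counts closed lattice walks weighted by $q^{\text{area}}$; see [11]. When $|q|<1$ the walks close to a large rectangle dominate. In this picture $r$ is the height of the rectangle, and $\Pi^{-4}$ counts the partitions that can be cut from its four corners.

## 4. A derivation on asymptotic expansions

We now separate the terms of Proposition 3.3 by showing that they are eigenvectors of a single linear operator.

Fix a multiple $N$ of $d$ and let $s$ range over $\frac1N\mathbb Z$. Functions on $\frac1d\mathbb Z$ are extended by zero. Let $\mathcal N$ be the space of formal sums
$$
\kappa^{-s^2/16}\sum_{\rho\ne0}Y_\rho(s)\,\rho^{Ns}, \tag{4.1}
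$$
where the $Y_\rho$ are polynomials and, for each $\epsilon>0$, only finitely many terms have $|\rho|\ge\epsilon$.

We say that a function *has the expansion* (4.1) if, for every $\epsilon>0$, it differs from the sum of the terms with $|\rho|\ge\epsilon$ by $O(|\kappa|^{-s^2/16}\epsilon^{Ns})$ as $s\to+\infty$. Expansions are unique. Indeed, a difference operator with constant coefficients reduces a finite sum $\sum Y_\rho(s)\rho^{Ns}$ to a nonzero multiple of any one exponential occurring in it.

Define an operator $\partial$ on $\mathcal N$ by replacing each $Y_\rho$ with its derivative. A periodic function of $s$ is a linear combination of exponentials, so multiplication by it acts on $\mathcal N$ and commutes with $\partial$.

The shift $c(s)\mapsto c(s-1/N)$ is invertible on $\mathcal N$ and commutes with $\partial$. It multiplies each $\rho$ by $\kappa^{1/(8N^2)}$, which has absolute value less than $1$. Hence formal Laurent series in the shift act on $\mathcal N$. Letting $E^{-1/N}$ act as the shift, we make $\mathcal N$ a vector space over the field
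$$
\mathcal K=\mathbb C((E^{-1/N})),
$$
and $\partial$ is $\mathcal K$-linear. We regard $a(\zeta x)$, $b(\zeta x)$ and $\ell$ as elements of $\mathcal K$ through $x=E^{-1/d}$.

Let $\Lambda:\mathcal N\to\mathbb C$ be the $\mathbb C$-linear functional that restricts a sum to $s=4m$, $m\in\mathbb Z$, and takes the coefficient of $\kappa^{-m^2}(t\lambda)^{2m}$. Put
$$
\vartheta=\sum_{j\in\mathbb Z}\gamma^j\kappa^{j^2}=\prod_{n\ge1}(1-\kappa^{2n})(1+\gamma\kappa^{2n-1})(1+\gamma^{-1}\kappa^{2n-1}),
$$
the equality being Jacobi's triple product identity. The number $\gamma$ is real, and no nonzero integer power of $\kappa$ is real. Hence $\vartheta\ne0$.

**Proposition 4.2.** *There are elements $S_{\zeta,\omega}\in\mathcal N$, for $\zeta^d=\omega^{2d}=1$, with the following properties.*

(i) *The function $\zeta^{ds}a_s$ has the expansion $(2d\,\Pi^4)^{-1}\sum_\omega S_{\zeta,\omega}$.*

(ii) *$4\,\partial S_{\zeta,\omega}=\bigl(a(\zeta x)+b(\zeta\omega^2x)+2\ell\bigr)S_{\zeta,\omega}$.*

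(iii) *$\Lambda(S_{\zeta,\omega})=\vartheta$.*

*Moreover,*
$$
\frac{\mu_{4m}}{4m}=\vartheta\,\Pi^{-4}(t\lambda)^{2m}\kappa^{-m^2}(1+o(1)). \tag{4.3}
$$

*Proof.* Fix $\omega$. For $Y=\sum_kY_k(r,s)u^k\in\mathbb C[r,s][[u]]$ put
$$
\langle Y\rangle=\omega^{ds}\lambda^s\sum_{k\ge0}\ \sum_{r\in\mathbb Z}(\gamma q^{k/2})^r\kappa^{r^2-rs/2}Y_k(r,s),\qquad s\in\tfrac1d\mathbb Z .
$$
On a progression $s=s_0+4m$, the substitution $r=m+j$ turns the inner sum into
$$
\kappa^{-s^2/16}(\gamma q^{k/2})^m\sum_{j\in\mathbb Z}(\gamma q^{k/2})^j\kappa^{(j-s_0/4)^2}\,Y_k\Bigl(j+\frac{s-s_0}4,\,s\Bigr). \tag{4.4}
$$
The last series converges to a polynomial in $s$. So the formal sum over $k$ defines an element of $\mathcal N$, and
$$
\partial\langle Y\rangle=\langle(\partial_s+\tfrac14\partial_r)Y\rangle,\qquad
E^{-1/d}\langle Y\rangle=\langle\omega^{-1}\lambda^{-1/d}u\,Y(r,s-\tfrac1d)\rangle . \tag{4.5}
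$$

Define
$$
X=\tfrac s2\phi_\omega+r(2\ell-\phi_\omega)+\beta_\omega,\qquad S_{\zeta,\omega}=\zeta^{ds}\langle e^X\rangle .
$$
By (4.5) and (3.2), $E^{-1/d}\langle Be^X\rangle=\langle x(u)Be^X\rangle$ for every $B\in\mathbb C[[u]]$. Hence any power series in $x$ can be moved across the bracket. Since
$$
(\partial_s+\tfrac14\partial_r)X=\tfrac14(\phi_\omega+2\ell),
$$
we obtain (ii) for $\zeta=1$. Conjugation by multiplication with $\zeta^{ds}$ replaces the operator $x$ with $\zeta x$, and this gives (ii) in general.

For (i), compare $\langle e^X\rangle$ with Proposition 3.3. The terms with $|r-s/4|>s/8$ (in the ordinary sense) contribute $O(C^s|\kappa|^{-3s^2/64})$, both to the sum in that proposition and to each inner sum above. In the remaining range, the exponential in Proposition 3.3 differs from the part of $e^X$ of degree at most $M$ in $u$ by $O(u^M)=O(|q|^{Ms/16})$. Also
$$
\sum_r\bigl|\lambda^s\gamma^r\kappa^{r^2-rs/2}\bigr|\le C^s|\kappa|^{-s^2/16},
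$$
with $C$ independent of $M$. Since $M$ is arbitrary, (i) follows.

Finally, $e^X=1+O(u)$. Taking $s_0=0$ in (4.4) gives (iii). It also gives (4.3), by (i) and Proposition 2.3(i). ∎

**Corollary 4.6.** *The $d$ series $a(\zeta x)$ are linearly independent over $\mathbb C$, and so are the $b(\zeta x)$.*

*Proof.* If $\sum_\zeta c_\zeta a(\zeta x)=0$, then $\sum_{\zeta,\omega}c_\zeta S_{\zeta,\omega}=0$ by (i). Give the additive group of $\mathcal K$ a translation-invariant total order. Let $a(\zeta_0x)$ and $b(\zeta_1x)$ be the largest members of the two families.

By Proposition 2.3(iv), the eigenvalue $a(\zeta_0x)+b(\zeta_1x)+2\ell$ occurs in (ii) only for $\zeta=\zeta_0$ and $\omega^2=\zeta_1/\zeta_0$. Eigenspaces for distinct eigenvalues are independent, so
$$
c_{\zeta_0}(S_{\zeta_0,\omega}+S_{\zeta_0,-\omega})=0 .
$$
Applying $\Lambda$ gives $c_{\zeta_0}=0$. The space of relations is invariant under the substitutions $x\mapsto\zeta x$, so every $c_\zeta$ vanishes. The statement for $b$ follows from Proposition 2.3(iii). ∎

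## 5. Recovering the Hamiltonian

**Theorem 5.1.** *Let $v$ and $v'$ be primitive real trigonometric polynomials, let $t,t'>0$, and let $q,q'\in\mathbb T$, where $q$ is not a root of unity. Then $(q,t,v)$ and $(q',t',v')$ have the same density of states if and only if $q'=q^{\pm1}$ and one of the following holds.*

(a) *$t'=t$, and $v'(w)$ is $v(cw)$ or $v(c/w)$ for some $c\in\mathbb T$.*

(b) *After rotations of $w$, there is a $\lambda>0$ such that*
$$
v=v_0+\lambda(w+w^{-1}),\qquad v'=v_0+t(w+w^{-1}),\qquad t'=\lambda .
$$

*Proof.* The conditions are sufficient. Inverting $q$ corresponds to $n\mapsto-n$ in (1.1). Case (a) follows by a change of the variable $w$, and case (b) from the trace-preserving automorphism $U\mapsto V$, $V\mapsto U^{-1}$.

Conversely, suppose that the moments agree. Rotate so that $v_{\pm d}=\lambda>0$ and $v'_{\pm d'}=\lambda'>0$. Take the absolute value of section 3, with $|q|<1$. Primes will indicate objects attached to the second triple.

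*Step 1: the leading term.* The moment $\mu'_n$ is a sum of at most $(2d'+3)^n$ terms, each a product of $n$ coefficients and a power of $q'$. If $|q'|=1$ it would be $O(C^n)$, contrary to (4.3). So $q'$ is not a root of unity, and after inverting it we may assume $|q'|<1$.

Sections 2–4 now apply to both triples. Taking ratios of consecutive terms in (4.3), we get
$$
\Bigl(\frac{t\lambda}{t'\lambda'}\Bigr)^2\Bigl(\frac{\kappa'}{\kappa}\Bigr)^{2m+1}\longrightarrow1 .
$$
Hence $(\kappa'/\kappa)^2=1$, and $\kappa/\kappa'$ equals the positive real number $(t\lambda/t'\lambda')^2$. Therefore
$$
\kappa'=\kappa,\qquad t'\lambda'=t\lambda . \tag{5.2}
$$

If $d=d'=1$, then $q'=q$. In this case $\mu_1=v_0$ and $\mu_2=v_0^2+2t^2+2\lambda^2$, so (5.2) gives $\{t,\lambda\}=\{t',\lambda'\}$. This is (a) or (b). By symmetry we may now assume $d\ge d'$ and $d\ge2$.

*Step 2: the eigenvalues.* Take $N=dd'$. The two determinations of $\kappa^{-s^2/16}$ differ by a periodic function of $s$. So the two triples give the same $\mathcal N$, the same $\partial$, the same action of $\mathcal K$ and the same $\Lambda$.

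The function equal to $\mu_s/s$ at positive integers and to $0$ elsewhere is $d^{-1}\sum_\zeta\zeta^{ds}a_s$. Its expansion is
$$
\mathbf m=\frac1{2d^2\Pi^4}\sum_{\zeta,\omega}S_{\zeta,\omega}.
$$
For $\Phi\in\mathcal K$, let $\mathbf m_\Phi$ be the component of $\mathbf m$ in the $\Phi$-eigenspace of $4\partial$. By Proposition 4.2,
$$
\frac{\Lambda(\mathbf m_\Phi)}{\Lambda(\mathbf m)}=\frac1{d^2}\,\#\bigl\{(\zeta_0,\zeta_1):\zeta_0^d=\zeta_1^d=1,\ a(\zeta_0x)+b(\zeta_1x)+2\ell=\Phi\bigr\}.
$$
The left side is the same for both triples.

Let $\mathcal G$ be a finitely generated additive subgroup of $\mathcal K$ containing all the series involved. Its group algebra $\mathbb C[\mathcal G]$ is a ring of Laurent polynomials, and so has unique factorization. Write $[g]$ for the basis element attached to $g\in\mathcal G$, and put
$$
A=\sum_{\zeta^d=1}[a(\zeta x)],\qquad B=\sum_{\zeta^d=1}[b(\zeta x)] .
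$$
We have shown that
$$
d^{-2}\,[2\ell]\,AB=d'^{-2}\,[2\ell']\,A'B' . \tag{5.3}
$$
By Proposition 2.3(i), the supports of $A$, $B$, $A'$ and $B'$ all have the same barycenter, namely $\sigma=\sum_n\mu_nE^{-n}/n$. Comparing barycenters in (5.3) gives $\ell=\ell'$.

*Step 3: factorization.* We claim that $d'=d$ and that $A$ equals $A'$ or $B'$.

Suppose $d\ge3$. By Corollary 4.6 the $a(\zeta x)$ extend to a basis of $\mathbb Q\mathcal G$. Dividing that basis by a suitable integer $n$, we obtain a basis of a lattice containing $\mathcal G$. In the corresponding variables,
$$
A=X_1^n+\dots+X_d^n ,
$$
which is irreducible. So $A$ is irreducible in $\mathbb C[\mathcal G]$, and it divides $A'$ or $B'$.

If $d'=1$, then $A'$ and $B'$ are units. If $d'=2$, they are binomials, whose irreducible factors are binomials. Both cases are impossible, so $d'\ge3$ and $A'$, $B'$ are irreducible too. Thus the support of $A$ is a translate of the support of $A'$ or of $B'$. The translation is zero because the barycenters agree.

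Suppose $d=2$. Then $AB$ is not a unit, so $d'=2$. Put $f=a-\sigma$ and $g=b-\sigma$. By (5.3), the two lists $\pm f\pm g$ and $\pm f'\pm g'$ agree with multiplicities. After changing the signs of $f'$ and $g'$ as needed, we have $f+g=f'+g'$, and then $f-g=\pm(f'-g')$. So $f$ is $f'$ or $g'$, and the claim follows.

*Step 4: the potential.* By Proposition 2.3(iii), we can reflect and rotate $v'$ so that $a'=a$. Proposition 2.3(ii) then gives
$$
E'_+(w)=E_+(cw),\qquad c=(\lambda'/\lambda)^{1/d}>0 .
$$
By (2.2), $v'_j=c^jv_j$ for $-d<j<d$. Since $v$ is primitive and $d\ge2$, some $v_j$ with $0<j<d$ is nonzero. The relations $v_{-j}=\overline{v_j}$ and $v'_{-j}=\overline{v'_j}$ now force $c=1$. Thus $v'=v$ and $E'_+=E_+$, and (5.2) gives $t'=t$.

*Step 5: the frequency.* By (5.2), $q'=\zeta q$ with $\zeta^d=1$. Suppose $\zeta\ne1$. By primitivity there is a least $k>0$ with $v_{d-k}\ne0$ and $\zeta^k\ne1$, and $k<d$. Then
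$$
\begin{aligned}
v(q'w)-v(qw)&=v_{d-k}\,\kappa\,(q'^{-k}-q^{-k})\,w^{d-k}+\cdots,\\
v(w/q')-v(w/q)&=v_{d-k}\,\kappa^{-1}(q'^{k}-q^{k})\,w^{d-k}+\cdots .
\end{aligned}
$$
By (2.2), the coefficient of $w^{-d-k}$ in $E'_+-E_+$ is
$$
\frac{t^2\kappa\,v_{d-k}}{\lambda^2(1-\kappa)^2}\,\bigl(q'^k+q'^{-k}-q^k-q^{-k}\bigr).
$$
This coefficient vanishes, so $q'^k=q^{k}$ or $q'^k=q^{-k}$. The first contradicts $\zeta^k\ne1$, and the second makes $q$ a root of unity. Hence $q'=q$. ∎

## 6. Applications

We return to the ordinary absolute value, and first to the Hamiltonians of [1].

**Corollary 6.1.** *Suppose $\tau^2/\pi$ is irrational, and let $f$ and $g$ be nonconstant real polynomials. If $\frac12P_\tau^2+f(Q_\tau)$ and $\frac12P_\tau^2+g(Q_\tau)$ have the same distribution under the trace, then they are conjugate by a translation of $L^2(\mathbb R)$.*

*Proof.* Put $U=-e^{2i\tau P}$ and $V=e^{i\tau Q}$, so that $VU=qUV$ with $q=e^{-2i\tau^2}$. The first operator is $t(U+U^*)+v(V)$, where
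$$
t=\frac1{8\tau^2},\qquad v(e^{ix})=\frac1{4\tau^2}+f(\tau^{-1}\sin x).
$$
The second has the same form, with a potential $v'$. Passing to primitive potentials replaces $q$ by positive powers $q^k$ and $q^{k'}$. Theorem 5.1 gives $q^{k'}=q^{\pm k}$, so $k=k'$. Since $t'=t$, case (b) reduces to case (a). Finally $v(-1/w)=v(w)$, so in either case $v'(w)=v(cw)$ for some $c\in\mathbb T$. A translation fixes $U$ and multiplies $V$ by $c$. ∎

Next we pass from the measure to the set. Let $q$ not be a root of unity. The spectrum $\Sigma$ of $H_w$ is the support of $\nu$, and by the Thouless formula [5] the Lyapunov exponent is
$$
L(E)=\int\log|E-E'|\,d\nu(E')-\log t\ \ge0 .
$$

**Corollary 6.2.** *Let $v,v'$ be primitive, and let neither $q$ nor $q'$ be a root of unity. Suppose that $L=0$ on $\Sigma$, as is the case when $\sum_j6^{|j|}|v_j|\le t$. If the spectrum of $(q',t,v')$ is contained in $\Sigma$, then $q'=q^{\pm1}$, and $v'(w)$ is $v(cw)$ or $v(c/w)$ for some $c\in\mathbb T$.*

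*Proof.* Both measures have finite logarithmic energy, and
$$
\iint\log|E-E'|\,d(\nu-\nu')\,d(\nu-\nu')=\int L\,d\nu-2\int L\,d\nu'+\int L'\,d\nu'\ge0 .
$$
The left side is strictly negative unless $\nu=\nu'$ [13, Lemma I.1.8]. So Theorem 5.1 applies.

For the sufficient condition, let $L(E,\epsilon)$ be the Lyapunov exponent of the transfer matrices over the circle $|w|=e^\epsilon$. By Avila's global theory [3], it is convex in $\epsilon$ with integer right derivatives, and its right derivative at $0$ is positive when $E\in\Sigma$ and $L(E)>0$. Such an $E$ would have $L(E,\log6)\ge\log6$. But $|E-v(w)|\le4t$ for $E\in\Sigma$ and $|w|=6$, so the transfer matrices there have norm at most $5$. ∎

**Corollary 6.3.** *For each $d$ there are an integer $n(d)$ and a finite set $F_d$ of roots of unity with the following property. Let $v,v'$ be primitive of degree at most $d$, and let $q\in\mathbb T\setminus F_d$. If $\mu_n=\mu'_n$ for $n\le n(d)$, then $q'=q^{\pm1}$ and (a) or (b) of Theorem 5.1 holds.*

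*Proof.* The differences $\mu_n-\mu'_n$ are polynomials in the real and imaginary parts of the data. By Hilbert's basis theorem, finitely many of them generate the same ideal as all of them. The pairs of triples that have equal moments but violate the conclusion form a semialgebraic set. Its projection to the $q$-circle is semialgebraic, and by Theorem 5.1 it consists of roots of unity. A countable semialgebraic set is finite. ∎

*Remark.* The argument gives no explicit bound for $n(d)$. I have not shown that the set $\Sigma$ determines the operator when $L$ is positive somewhere on it. The method also uses in an essential way that $v$ is a polynomial, and says nothing about general analytic potentials.

## Appendix: Failure of rigidity for step functions

Some hypothesis on the potential is needed. Let $t=1$, and let $q$ not be a root of unity. Choose a short arc $I$ disjoint from $qI$, and let $S\subset I$ be the union of two disjoint closed arcs of different lengths. Put
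$$
v=1_S+2\cdot1_{qS},\qquad v'=2\cdot1_S+1_{qS}.
$$
If $v'$ were a rotation of $v$ we would have $q^2S=S$. If it were a reflection of $v$, then $S$ would be symmetric. Both are false.

Along any orbit, $v$ is a concatenation of the blocks $(0)$ and $(1,2)$, and $v'$ is the same concatenation of $(0)$ and $(2,1)$. Put
$$
T_c=\begin{pmatrix}E-c&-1\\1&0\end{pmatrix}.
$$
Then $\operatorname{tr}T_2T_1=\operatorname{tr}T_1T_2$ and $\operatorname{tr}T_0T_2T_1=\operatorname{tr}T_0T_1T_2$. By Fricke's classical trace theorem for $SL_2$, every word in $T_0$ and $T_2T_1$ has the same trace as the corresponding word in $T_0$ and $T_1T_2$.

On a string of whole blocks with periodic boundary conditions, the characteristic polynomial of the operator is this trace minus $2$. So the two operators have the same eigenvalues on every such string. Letting the length tend to infinity, we see that $v$ and $v'$ have the same density of states.

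## References

1. W. Arveson, *Discretized CCR algebras*, J. Operator Theory 26 (1991).
2. W. Arveson, *$C^*$-algebras and numerical linear algebra*, J. Funct. Anal. 122 (1994).
3. A. Avila, *Global theory of one-frequency Schrödinger operators*, Acta Math. 215 (2015).
4. A. Avila and S. Jitomirskaya, *The Ten Martini Problem*, Ann. of Math. 170 (2009).
5. J. Avron and B. Simon, *Almost periodic Schrödinger operators II. The integrated density of states*, Duke Math. J. 50 (1983).
6. D. Damanik and M. Goldstein, *On the inverse spectral problem for the quasi-periodic Schrödinger equation*, Publ. Math. IHÉS 119 (2014).
7. D. Damanik, M. Goldstein and M. Lukic, *The isospectral torus of quasi-periodic Schrödinger operators via periodic approximations*, Invent. Math. 207 (2017).
8. L. Ge, S. Jitomirskaya and J. You, *The supercritical Ten Martini Problem*, arXiv:2611.13068.
9. D. Gieseker, H. Knörrer and E. Trubowitz, *The Geometry of Algebraic Fermi Curves*, Academic Press, 1993.
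10. R. Killip and B. Simon, *Sum rules for Jacobi matrices and their applications to spectral theory*, Ann. of Math. 158 (2003).
11. S. Ouvry and S. Wu, *The algebraic area of closed lattice random walks*, arXiv:1810.04098.
12. J. Rosenblatt and P. Seymour, *The structure of homometric sets*, SIAM J. Algebraic Discrete Methods 3 (1982).
13. E. B. Saff and V. Totik, *Logarithmic Potentials with External Fields*, Springer, 1997.
14. J. Tits, *Free subgroups in linear groups*, J. Algebra 20 (1972).
15. C. M. Bender and T. T. Wu, *Anharmonic oscillator II. A study of perturbation theory in large order*, Phys. Rev. D 7 (1973).
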